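\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\F}{\mathscr{F}}

\begin{document}

\title{Counterexamples on the growth rate of harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient and the frequency of harmonic functions on complete manifolds with non-negative Ricci curvature. The sharp Euclidean gradient estimate in a ball, known to hold on surfaces, fails in every dimension $n\geq 4$. Both parts of Colding--Minicozzi's conjecture on frequency fail for every $n\geq 3$ and every asymptotic volume ratio in $(0,1)$. For each volume ratio in $(0,\frac12)$, we obtain a harmonic function with unbounded frequency which is $O(r^{1+\epsilon})$ for all $\epsilon>0$, and also a manifold on which every polynomial growth harmonic function is constant.
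\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M^n$ be a complete Riemannian manifold with $Rc\geq 0$, let $p\in M^n$ and $\rho=d(p,\cdot)$. We consider two measures of the growth of a harmonic function $u$: the size of $|\nabla\ln u|$ when $u$ is positive on a ball, and the frequency when $u$ is defined on all of $M^n$. Xu \cite{X2} bounded the first sharply on surfaces, and the second for functions of linear growth. This paper examines whether those restrictions can be removed.

For a positive harmonic function on $B_1(p)$, Cheng and Yau \cite{CY} proved $|\nabla\ln u|\leq C(n)/(1-\rho)$. In $\R^n$ the optimal form of this estimate is
\begin{equation}\label{euc}
|\nabla \ln u|\leq \frac{n-1}{1-\rho}+\frac{1}{1+\rho},
\end{equation}
with equality for the Poisson kernel along its axis. Xu proved (\ref{euc}) on all surfaces with $Rc\geq0$, and asked whether it holds in higher dimensions \cite[Theorem 1.2, Question 3.7]{X2}. The equality case on surfaces was determined in \cite{HXY}. For $n\geq3$, Hu and Yu \cite{HY} obtained the upper bound $2(2n-3)/(1-\rho^2)$. Our first result answers the question for $n\geq4$.

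\begin{theorem}\label{thm grad}
Let $n\geq 4$ and $s\in[0,1)$. There are a complete metric on $\R^n$ with $Rc\geq0$, a positive harmonic function $u$ on $B_1(p)$, and a point $x$ with $d(p,x)=s$, such that
\[
|\nabla\ln u|(x)>\frac{n-1}{1-s}+\frac1{1+s}.
\]
The metric can be chosen $(1+\epsilon)$-bi-Lipschitz to the Euclidean one for any $\epsilon>0$.
\end{theorem}

Now let $n\geq3$, and assume that $M^n$ has \textbf{maximal volume growth}, that is, $\mathrm V_M=\lim_{r\to\infty}\mathrm{Vol}(B_r(p))/(\omega_nr^n)>0$. Let $G$ be the minimal positive Green function with pole $p$, and $b=[n(n-2)\omega_nG]^{\frac1{2-n}}$. Colding and Minicozzi \cite{CM1} defined the \textbf{frequency} $\F_u=D_u/I_u$, where
\[
I_u(r)=r^{1-n}\int_{b=r}u^2|\nabla b|,\qquad D_u(r)=r^{2-n}\int_{b\leq r}|\nabla u|^2=\frac r2I_u'(r).
\]
They made the following conjecture in \cite{CM2}; we use the formulation of \cite[Conjecture 1.3]{X2}.

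\begin{conj}\label{conj}
\begin{enumerate}
\item[(a)] Every non-constant harmonic function of polynomial growth on $M^n$ has bounded frequency.
\item[(b)] (Quantitative strong unique continuation.) For harmonic $u$ on $B_{2r}(p)$, the bound $\F_u\leq d$ on $[r,2r]$ implies $\F_u\leq C(n,d,\mathrm V_M)$ on $[0,r]$.
\end{enumerate}
\end{conj}

Part (a) is known when the tangent cone at infinity is unique \cite{X1}, and when $u$ has linear growth \cite[Theorem 1.5]{X2}. We disprove both parts for every volume ratio other than that of $\R^n$.

\begin{theorem}\label{thm freq}
Let $n\geq3$, $v\in(0,1)$ and $\ell=\lfloor \frac1{1-v}\rfloor$. There are a complete metric on $\R^n$ with $Rc\geq0$ and $\mathrm V_M=v$, and a non-constant harmonic function $u$, such that
\begin{enumerate}
\item[(i)] $|u|\leq C_\epsilon(1+\rho)^{\ell+\epsilon}$ for every $\epsilon>0$;
\item[(ii)] $\limsup_{r\to\infty}\F_u(r)=\infty$;
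\item[(iii)] $\F_u\leq \ell+1$ on $[r_i,2r_i]$ for some sequence $r_i\to\infty$.
\end{enumerate}
\end{theorem}

Here (i) and (ii) contradict (a), while (ii) and (iii) contradict (b), even if $C$ may depend on $M^n$ and $u$. For $v<\frac12$ we have $\ell=1$. Thus the growth exponent $1$ in Xu's frequency theorem cannot be increased.

Let $\mathscr H_d(M)$ be the space of harmonic functions which are $O(\rho^d)$ at infinity. It is finite dimensional by \cite{CM3}. If the tangent cone at infinity is unique, then some $\mathscr H_d(M)$ contains a non-constant function \cite{Di,X1}, and $\dim\mathscr H_d(M)\to\infty$ as $d\to\infty$ \cite{Hu}. Xu derived the existence of such a function from Conjecture \ref{conj}(b) \cite[Theorem 1.4]{X2}, and left open whether maximal volume growth alone is enough. Non-existence was known for linear volume growth \cite{So}. We prove the following.

\begin{theorem}\label{thm dim}
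Let $n,v,\ell$ be as in Theorem \ref{thm freq}. There is a complete metric on $\R^n$ with $Rc\geq0$ and $\mathrm V_M=v$, such that
\[
\dim\bigcup_{d\geq0}\mathscr H_d(M)\leq\dim\mathscr H_{\ell-1}(\R^n).
\]
In particular, if $v<\frac12$, every polynomial growth harmonic function on this manifold is constant.
\end{theorem}

We do not decide (\ref{euc}) for $n=3$, nor whether $\frac12$ is optimal in Theorem \ref{thm dim}; see Questions \ref{q1} and \ref{q2}.

The metrics in Theorems \ref{thm freq} and \ref{thm dim} are close to cones whose cross sections vary slowly and have a fixed volume form. This construction is due to Colding and Naber \cite{CN}, following Perelman's example \cite{Pe}. Moving a solution from one eigenmode to another goes back to the examples of Pli\'s \cite{Pl} and Meshkov \cite{Me} in unique continuation; see also \cite{KLP}. The closest work is \cite{O1,O2}, where finitely many modes are permuted periodically to disprove Yau's Euclidean upper bound for $\dim\mathscr H_k(M)$. In \cite{O2} this is done by eigenvalue crossings, small controls and a fixed point argument, and these three ingredients also appear here. We need to reach arbitrarily high modes, and for this we show that one solution can be carried exactly along any suitable path of eigenfunctions. Non-existence then follows by applying this to decaying solutions and using Green's identity.

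The paper has two independent parts. Part I proves Theorem \ref{thm grad} by a first variation at the Euclidean metric. In Part II, Sections \ref{sec prof} and \ref{sec path} set up the metrics and the paths, and Section \ref{sec trans} proves the transport result. Theorems \ref{thm freq} and \ref{thm dim} are proved in Sections \ref{sec freq} and \ref{sec dim}.

\section*{Part I. The gradient estimate in a geodesic ball}

In this part $m=n-2\geq2$, the number $s\in[0,1)$ is fixed, and $J=\frac{n-1}{1-s}+\frac1{1+s}$. Points of $\R^n$ are written $(z,x')\in\R\times\R^{n-1}$, and $y=|x'|$. Put $p=0$, $e=(1,0)$ and $x_s=se$. We write $B$ for the Euclidean unit ball and $\rho$ for the Euclidean norm.

\section{A deformation of the Euclidean ball}

We concentrate positive Ricci curvature near the segment from $x_s$ to $e$. This lengthens the segment, and makes a narrow dent in the unit sphere at $e$. Fix $\chi\in C_c^\infty((s,1))$ with $0\leq\chi\leq1$, and numbers $\gamma\in(0,1)$, $\delta>0$. Define
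\begin{gather*}
f(y)=(\delta^2+y^2)^{-\gamma/2},\qquad V=1+\epsilon\chi(z)f(y),\qquad \phi(y)=y+\epsilon\int_0^y\big(f-f(0)\big),\\
g_\epsilon=V^2dz^2+dy^2+\phi^2g_{\Sp^m}.
\end{gather*}
Warped metrics of a similar form were used by Kasue and Washio \cite{KW}. For small $\epsilon$, the metric $g_\epsilon$ is smooth on $\R^n$ and $(1+O(\epsilon))$-bi-Lipschitz to the Euclidean metric. Also $d(p,x_s)=s$, and $\partial_z$ is a unit vector at $x_s$.

\begin{lemma}\label{lem ric}
For all small $\epsilon>0$, we have $Rc(g_\epsilon)\geq0$.
\end{lemma}

\begin{proof}
The slices $N=\{z=\mathrm{const}\}$ are totally geodesic. Hence the mixed components of $Rc$ vanish, the normal component is $-V^{-1}\Delta_NV$, and the tangential part is $Rc_N-V^{-1}\nabla_N^2V$. We have
\[
f'\leq0,\qquad f''\leq(\gamma+1)\frac{|f'|}y,\qquad \phi''=\epsilon f',\qquad 1-\epsilon f(0)\leq\phi'\leq1,\qquad\phi\leq y.
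\]
Since $\gamma+1<m$, for small $\epsilon$ we get
\[
\Delta_Nf=f''+m\frac{\phi'}\phi f'\leq\frac{|f'|}{y}\big[\gamma+1-m(1-\epsilon f(0))\big]\leq0.
\]
In the direction $\partial_y$, we have $Rc_N=-m\phi''/\phi\geq m\epsilon|f'|/y\geq V^{-1}V_{yy}$. In the directions tangent to $\Sp^m$, we have $Rc_N\geq0$ and $\nabla^2_NV\leq0$.
\end{proof}

For small $\epsilon$, the unit ball of $g_\epsilon$ about $p$ is a smooth domain $\{\rho\xi:\rho<R_\epsilon(\xi),\ \xi\in\partial B\}$, depending smoothly on $\epsilon$. By the first variation of length, $\eta=\partial_\epsilon R_\epsilon|_{\epsilon=0}$ is given by
\begin{equation}\label{eta}
\eta(\xi)=-\cos^2\theta\int_0^1\chi(t\cos\theta)f(t\sin\theta)\,dt,\qquad \cos\theta=\xi\cdot e.
\end{equation}
On functions of $(z,y)$, the derivative of the Laplacian at $\epsilon=0$ is
\begin{equation}\label{dlap}
\dot\Delta=-2\chi f\partial_z^2-\chi'f\partial_z+\chi f'\partial_y+m\Big(\frac1y\int_0^yf\Big)'\partial_y.
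\end{equation}
Let $P_\epsilon(x,\xi)$ be the Poisson kernel of this ball, with the boundary parametrized by $\xi\in\partial B$ and measured by the Euclidean $d\xi$. It is smooth in $(\epsilon,x,\xi)$ for interior $x$. Put
\[
\Phi(\epsilon)=(\partial_z-J)P_\epsilon(\cdot,e)\big|_{x_s}.
\]
Then $\Phi(0)=0$. As $P_\epsilon(\cdot,e)$ is positive and harmonic, Theorem \ref{thm grad} will follow once $\Phi'(0)>0$.

Let $G_B$ be the Dirichlet Green function of $B$. Holding $J$ fixed when differentiating, set
\[
u=P_0(\cdot,e),\qquad W=(\partial_s-J)G_B(x_s,\cdot),\qquad Q=(\partial_s-J)P_0(x_s,\cdot).
\]
From $P_0(x,\xi)=(1-|x|^2)/(n\omega_n|x-\xi|^n)$, we obtain on $\partial B$
\[
-W_\rho=Q=-\frac{(1+s)^2}{2\omega_n}\frac{|\xi-e|^2}{|\xi-x_s|^{n+2}},\qquad u_\rho=-\frac{2}{n\omega_n|\xi-e|^n}.
\]
Harmonicity gives $W=0$ and $W_{\rho\rho}=(n-1)Q$ on $\partial B$, so $W=O(|x-e|^3)$ near $e$. For functions $\psi(\theta)$ we have, with $c=c(n,s)>0$,
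\begin{equation}\label{weight}
\int_{\partial B}\psi\,Qu_\rho=c\int_0^\pi\psi\,\Theta\,d\theta,\qquad
\Theta=\cos^m\Big(\frac\theta2\Big)\Big(\frac{(1-s)^2}{1+s^2-2s\cos\theta}\Big)^{\frac{n+2}2}.
\end{equation}

\begin{lemma}\label{lem var}
$\displaystyle\Phi'(0)=\int_BW\,\dot\Delta u-\int_{\partial B}\eta\,Qu_\rho$.
\end{lemma}

\begin{proof}
Let $\psi(\theta)\geq0$ be smooth on $\partial B$, and let $u^\psi$ be its Euclidean harmonic extension. The derivative $\dot u$ of $\int P_\epsilon(\cdot,\xi)\psi\,d\xi$ at $\epsilon=0$ satisfies $\Delta\dot u=-\dot\Delta u^\psi$ in $B$, and $\dot u=-\eta u^\psi_\rho$ on $\partial B$. Therefore
\[
(\partial_z-J)\dot u(x_s)=\int_BW\dot\Delta u^\psi-\int_{\partial B}\eta Q\,u^\psi_\rho.
\]
Let $\psi$ be an approximate identity with support shrinking to $e$. The left side tends to $\Phi'(0)$.

Away from $e$, $u^\psi\to u$ smoothly up to the boundary, and $W$ is integrable. Near $e$, the operator $\dot\Delta$ has order one because $\chi=0$ there. Thus $|W\dot\Delta u^\psi|\leq C(1-\rho)|\nabla u^\psi|\leq Cu^\psi$ near $e$. Since $u^\psi\to u$ in $L^1(B)$, the first integral converges.

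The Dirichlet-to-Neumann map $\Lambda$ is symmetric, so the second integral equals $\int\psi\,\Lambda(\eta Q)$ and tends to $\Lambda(\eta Q)(e)$. As $\eta Q=O(|\xi-e|^2)$, the Poisson formula gives $\Lambda(\eta Q)(e)=\int_{\partial B}\eta Qu_\rho$.
\end{proof}

\section{Failure of the Euclidean gradient estimate}

\begin{proof}[Proof of Theorem \ref{thm grad}]
\textbf{Step (1)}. Let $\delta\to0$ in Lemma \ref{lem var}, with $\gamma$ fixed. Then $f\to y^{-\gamma}$, and the last coefficient in (\ref{dlap}) tends to $-\frac{m\gamma}{1-\gamma}y^{-\gamma-1}$. The function $u_y/y=-nu/|x-e|^2$ is smooth away from $e$. We also have $W=O(|x-x_s|^{1-n})$ near $x_s$, and $Wu_y/y=O(|x-e|^{2-n})$ near $e$. So dominated convergence shows that $\Phi'(0)$ tends to
\begin{equation}\label{limit}
A(\gamma)=c\int_0^{\pi/2}\frac{\cos^2\theta}{\sin^\gamma\theta}\Big(\int_0^1\frac{\chi(t\cos\theta)}{t^\gamma}dt\Big)\Theta\,d\theta-\frac{m\gamma}{1-\gamma}\,\Xi(\gamma)+E(\gamma),
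\end{equation}
where $\Xi(\gamma)=\int_BWy^{-\gamma-1}u_y$, and $E(\gamma)$ comes from the first three terms of (\ref{dlap}). Those terms are supported away from $x_s$ and $e$, and give integrands bounded by $Cy^{-\gamma}$. Since $y^{-1}$ is integrable on $B$, the term $E(\gamma)$ stays bounded as $\gamma\to1$.

\textbf{Step (2)}. We compute $\lim_{\gamma\to1}\Xi(\gamma)$. Near $x_s$,
\[
W\frac{u_y}{y}=c_1\frac{z-s}{|x-x_s|^{n}}+O(|x-x_s|^{2-n}).
\]
The first term is odd in $z-s$, so it contributes nothing on a ball centered at $x_s$. The remainder times $y^{-1}$ is integrable, and so is the integrand with $\gamma=1$ near $e$. Hence $\Xi(\gamma)\to\Xi(1)$, where $\Xi(1)$ is a principal value at $x_s$.

Differentiating $\Delta u=0$ gives $\Delta u_y=my^{-2}u_y$. Apply Green's formula to $W$ and $u_y$ on $B\setminus(B_r(x_s)\cup B_r(e))$. This is allowed across the axis, because $u_y$ is locally in $W^{2,1}$. The boundary terms on $\partial B_r(e)$ are $O(r)$. On $\partial B_r(x_s)$ the leading terms are odd in $z-s$, and the others contribute $O(r)$. Since $u_y=u_\rho\sin\theta$ on $\partial B$, we get
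\[
m\,\Xi(1)=\int_{\partial B}Qu_y=c\int_0^\pi\Theta\sin\theta\,d\theta.
\]
On $[0,\frac\pi2]$, the measures $(1-\gamma)\sin^{-\gamma}\theta\,d\theta$ converge to the unit mass at $0$, and $\Theta(0)=1$. Thus (\ref{limit}) yields
\begin{equation}\label{balance}
\lim_{\gamma\to1}(1-\gamma)A(\gamma)=c\Big(\int_s^1\frac{\chi(t)}tdt-\int_0^\pi\Theta\sin\theta\,d\theta\Big).
\end{equation}

\textbf{Step (3)}. Both factors of $\Theta$ in (\ref{weight}) are at most $1$. Dropping one or the other gives
\[
\int_0^\pi\Theta\sin\theta\,d\theta\leq\min\Big\{\frac4n,\ \frac{(1-s)^2}{ns}\Big\}<\int_s^1\frac{dt}t.
\]
For the last inequality, use $\frac4n\leq1<\ln4$ if $s\leq\frac1n$, and $\frac{(1-s)^2}{ns}<1-s$ if $s>\frac1n$. So we can choose $\chi$ to make (\ref{balance}) positive. Then choose $\gamma$ close to $1$, and then $\delta$ small, so that $\Phi'(0)>0$. For small $\epsilon>0$ we have $\Phi(\epsilon)>0$, and Lemma \ref{lem ric} completes the proof.
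\end{proof}

The proof needs $y^{-\gamma}$ to be superharmonic on $\R^{n-1}$ for $\gamma$ near $1$, which is false for $n=3$.

\begin{question}\label{q1}
Does (\ref{euc}) hold on three-dimensional manifolds with $Rc\geq0$?
\end{question}

\section*{Part II. Frequency and existence of harmonic functions}

In this part $n\geq3$, and $\Sp=\Sp^{n-1}$ has the round metric $h_\circ$ with volume measure $\mu$. The norm of $L^2(\Sp,\mu)$ is $\|\cdot\|$. A dot denotes $\partial_t$ on the cylinder $\R\times\Sp$.

\section{Metrics with varying cross sections}\label{sec prof}

Let $h_t$ be a smooth family of metrics on $\Sp$, all with volume measure $\mu$, and let $w(t)>0$ be smooth and non-increasing. Put
\[
g=F^2(dt^2+h_t),\qquad F(t)=\exp\int_0^tw,\qquad q=\frac{(n-2)^2}4w^2+\frac{n-2}2\dot w.
\]
The second fundamental form $k=\frac12\dot h_t$ of the slices in $dt^2+h_t$ is trace-free. The Gauss--Codazzi equations and the formula for a conformal change give
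\begin{equation}\label{ricci}
\begin{aligned}
Rc(\partial_t,\partial_t)&=-(n-1)\dot w-|k|^2,\qquad Rc(\partial_t,\cdot)|_{T\Sp}=\operatorname{div}_{h_t}k,\\
Rc|_{T\Sp}&=Rc(h_t)-(n-2)w^2h_t-\dot wh_t-\dot k+2k^2-(n-2)wk.
\end{aligned}
\end{equation}
We call $(h_t,w)$ a \textbf{profile} if $Rc(g)\geq0$ and $q\geq0$. A profile is \textbf{finite} if it is independent of $t$ near $-\infty$ and near $+\infty$. These two values are its \textbf{left end} and \textbf{right end}. For example, $h_t=h_\circ$ with a slowly decreasing $w\leq1$ is a profile.

A function $u$ is $g$-harmonic if and only if $U=F^{\frac{n-2}2}u$ satisfies
\[
LU:=-\ddot U-\Delta_{h_t}U+qU=0.
\]
The operator $L$ is symmetric for $dt\,d\mu$, and preserves the functions with mean zero on each slice. From now on, all functions to which $L$ is applied have this property. For a finite profile, the first non-zero eigenvalue of $h_t$ has a positive lower bound. So $L:H^1\to H^{-1}$ is coercive on such functions, and we denote its inverse by $L^{-1}$.

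\begin{lemma}\label{lem prof}
Suppose that a profile equals $(h_\circ,1)$ for $t\leq0$, and that $w(t)\to w_\infty>0$ as $t\to\infty$. Then $g$ extends to a complete metric on $\R^n$, Euclidean near $p=0$, with $\mathrm V_M=w_\infty^{n-1}$. The harmonic functions with $u(p)=0$ correspond to the solutions of $LU=0$ which lie in $H^1(\{t\leq0\})$. The function $b$ depends only on $t$, with $\dot b/b\to w_\infty$, and
\begin{equation}\label{freq}
\F_u(b(t))=\frac b{\dot b}\Big(\frac d{dt}\ln\|U(t)\|-\frac{n-2}2w\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\rho=\int_{-\infty}^tF$ and $dF/d\rho=w$, and the slices have volume $n\omega_nF^{n-1}$. This proves the first assertion.

The slice mean $\bar u$ of a harmonic function satisfies $\partial_t(F^{n-2}\partial_t\bar u)=0$ and equals $u(p)$ for $t\leq0$, so it is constant. The second assertion follows by expanding in spherical harmonics on $\{t\leq0\}$.

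The same radial equation gives $b^{2-n}=(n-2)\int_t^\infty F^{2-n}$. Hence $\dot b/b\to w_\infty$ and $|\nabla b|=(b/F)^{n-1}$. Therefore $I_u(b(t))=\|u(t)\|^2$, which implies (\ref{freq}).
\end{proof}

Let $(h,w)$ be the right end of a finite profile. To an eigenfunction $\varphi$ of $-\Delta_h$ with eigenvalue $\lambda>0$, we attach the \textbf{rate}
\[
\kappa=\sqrt{\lambda+\tfrac14(n-2)^2w^2}.
\]
Suppose that, for large $t$, a function $Y$ lies in $H^1$ and solves $LY=0$. By separation of variables, either $Y=0$ for large $t$, or
\[
Y=ce^{-\kappa t}\varphi+O(e^{-\kappa't}),\qquad c>0,\quad\kappa'>\kappa,\quad\|\varphi\|=1,
\]
with all derivatives, for some eigenfunction $\varphi$ of rate $\kappa$. In the second case we say that $Y$ has \textbf{right tail} $\varphi$. Replacing $t$ by $-t$ defines the \textbf{left tail}.

\section{Paths of eigenfunctions on the sphere}\label{sec path}

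An \textbf{eigenpair} $(h,\varphi)$ consists of a metric on $\Sp$ with volume measure $\mu$, and a non-constant eigenfunction with $\|\varphi\|=1$. It is \textbf{round of degree $j$} if $h=h_\circ$ and $\varphi$ is a spherical harmonic of degree $j$. A \textbf{$w$-path} is a continuous, piecewise smooth path of eigenpairs along which $Rc(h)>(n-2)w^2h$.

\begin{lemma}\label{lem path}
Let $\ell\geq1$, $w>0$ and $w^{n-1}<\frac\ell{\ell+1}$. Any two round eigenpairs of degrees at least $\ell$ are joined by a $w$-path. They are also joined by $w$-paths to eigenpairs with eigenvalue arbitrarily close to $w^2\ell(\ell+n-2)$.
\end{lemma}

\begin{proof}
\textbf{Step (1)}. Write the points of $\Sp\subset\R^{n-2}\times\mathbb C$ as $(x,z)$, with $z=e^{i\phi}\sin\theta$ and $\theta\in[0,\frac\pi2]$. Fix $a\in(w^{n-1},1)$ and a small $\eta>0$. For $0\leq\tau\leq\tau_1:=a^{-1/\eta}$, set
\[
\hat h_\tau=d\theta^2+\gamma^2\sin^2\theta\,d\phi^2+\cos^2\theta\,g_{\Sp^{n-3}},\qquad\gamma=(1+\tau\sin^2\theta)^{-\eta}.
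\]
These metrics are smooth on $\Sp$, and $\hat h_0=h_\circ$. With $f=\gamma\sin\theta$ and $\sigma=\frac{\tau\sin^2\theta}{1+\tau\sin^2\theta}$, we compute
\[
\frac{f'}f\tan\theta=1-2\eta\sigma,\qquad
-\frac{f''}f=1-2\eta\sigma+2\eta\sigma\cot^2\theta\,\big[(1-2\eta\sigma)+2(1-\sigma)\big].
\]
The sectional curvatures of the coordinate planes of this doubly warped product are among these two quantities and $1$. Hence $Rc(\hat h_\tau)\geq(n-2)(1-2\eta)\hat h_\tau$.

The volume ratio $v(\tau)=\mathrm{Vol}(\hat h_\tau)/\mathrm{Vol}(h_\circ)$ decreases in $\tau$. At $\tau=\tau_1$ we have $\gamma=a(\tau_1^{-1}+\sin^2\theta)^{-\eta}\in[\frac a2,1]$, and $\gamma\to a$ almost everywhere as $\eta\to0$. So $v(\tau_1)\to a$. For small $\eta$, all the metrics $h=v(\tau)^{-\frac2{n-1}}\hat h_\tau$ therefore satisfy $Rc(h)>(n-2)w^2h$, and have the volume of $h_\circ$. By Moser's theorem \cite{Mo}, a smooth family of diffeomorphisms starting at the identity pulls their volume measures back to $\mu$. Thus every path of normalized eigenfunctions of the metrics $\hat h_\tau$ gives a $w$-path.

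\textbf{Step (2)}. The Laplacian of $\hat h_\tau$ preserves each of the following mutually orthogonal classes of functions:
\[
R(\theta),\qquad x_1R(\theta),\qquad R(\theta)\cos j\phi\quad(j\geq1).
\]
In each class the eigenvalue equation is an ordinary differential equation with only one independent solution bounded near $\theta=0$. So the eigenvalues are simple within the class, and they and their eigenfunctions depend smoothly on $\tau$.

There is a spherical harmonic of degree $j$ in the first class for even $j$, and in the second for odd $j$. Let $\lambda_j(\tau)$ be the eigenvalue branch which starts from it. Let $\nu_j(\tau)$ be the lowest eigenvalue in the class $R(\theta)\cos j\phi$; its eigenfunction at $\tau=0$ is $\operatorname{Re}z^j$. Then $\lambda_j(0)=\nu_j(0)=j(j+n-2)$.

As $\eta\to0$, the eigenvalues of $\hat h_{\tau_1}$ in each class converge to those for $\gamma\equiv a$. Indeed, the coefficients in the Rayleigh quotients are uniformly comparable to the round ones and converge almost everywhere. The upper bound follows from min-max and dominated convergence, and the lower bound from Rellich's theorem and weak lower semicontinuity. For $\gamma\equiv a$, the quotient on the first two classes is the round one, and the ground state in the third class is $\sin^{j/a}\theta\cos j\phi$. Hence
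\begin{equation}\label{eig}
\lambda_j(\tau_1)\to j(j+n-2),\qquad\nu_j(\tau_1)\to\frac ja\Big(\frac ja+n-2\Big).
\end{equation}

\textbf{Step (3)}. Let $j\geq\ell$ and choose $a<\frac j{j+1}$. For small $\eta$, (\ref{eig}) gives $\nu_j(\tau_1)>\lambda_{j+1}(\tau_1)$. Since $\nu_j(0)<\lambda_{j+1}(0)$, the two branches meet at some $\tau_*$. Follow the eigenfunction of $\nu_j$ from $0$ to $\tau_*$. Rotate it within the eigenspace to the eigenfunction of $\lambda_{j+1}$, and follow that one back to $\tau=0$. This joins degree $j$ to degree $j+1$. The unit sphere of each round eigenspace is connected, so the first assertion follows.

For the second, follow $\lambda_\ell$ to $\tau_1$. After rescaling, the eigenvalue is $v(\tau_1)^{\frac2{n-1}}\lambda_\ell(\tau_1)$. Choose $a$ close to $w^{n-1}$, and then $\eta$ small.
\end{proof}

\section{Transport of a decaying solution}\label{sec trans}

\begin{prop}\label{prop trans}
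Let a finite profile have right end $(h^0,w^0)$. Let $Y$ be a smooth function with right tail $\varphi^0$, such that $LY$ has compact support. Let $0<w^1<w^0$, and let $(h^s,\varphi^s)$, $0\leq s\leq1$, be a $w^0$-path. For any $T_0$ and $\delta>0$, there are a finite profile, with operator $L'$, and a smooth function $Y'$ such that
\begin{enumerate}
\item[(i)] the new profile equals the old one for $t\leq T_0$, and has right end $(h^1,w^1)$;
\item[(ii)] $L'Y'=LY$, and $Y'$ has right tail $\varphi^1$;
\item[(iii)] $\|Y'-Y\|_{H^1(\{t\leq T_0\})}<\delta$.
\end{enumerate}
The same holds with left and right interchanged and $t\geq T_0$ in place of $t\leq T_0$, if $w^1>w^0$ and the path is a $w^1$-path.
\end{prop}

\begin{proof}
Put $w^s=(1-s)w^0+sw^1$. We move along the path in $N$ steps of size $\epsilon=1/N$, and describe one of them. Its initial data are denoted by $h^-,w^-,\varphi^-,\kappa^-$, and its final data by $h,w^+,\varphi,\kappa$. We continue to write $L,Y$ for the operator and the function at the start of the step. The constants $c,C$, and those in $O(\cdot)$, depend only on the path and on $w^0,w^1$.

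\textbf{Step (1)}. Let $E$ be the span of the non-constant eigenfunctions of $h$ whose eigenvalues do not exceed that of $\varphi$, and let $\Pi$ be the orthogonal projection onto $E$. Using the metric $h$, let $H_\psi$ be the trace-free symmetric part of the endomorphism $\nabla\varphi\otimes d\psi$, for $\psi\in E$. Then $\|H_\psi\|_{C^2}\leq C\|\psi\|$. Define $\mathcal B:E\to E$ by $\mathcal B\psi=-\Pi\operatorname{div}(H_\psi\nabla\varphi)$. Since $\dim\Sp\geq2$,
\begin{equation}\label{control}
\langle\mathcal B\psi,\psi\rangle=\int_\Sp|H_\psi|^2\geq\frac12\int_\Sp|\nabla\varphi|^2|\nabla\psi|^2\geq c\|\psi\|^2.
\end{equation}
To see the last inequality, note that $\nabla\varphi\neq0$ on a dense set by unique continuation. So the last integral is positive for every non-constant $\psi$. The constant is uniform because the path is compact, and the unit vectors of all the spaces $E$ form a precompact subset of $C^1$.

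\textbf{Step (2)}. Choose $T$ large, depending on the current profile, on $Y$ and on $\epsilon$. Translate $t$ so that the current profile is constant for $t\geq-T$, and so that $LY$ and the region to be kept fixed lie in $\{t<-T\}$. Multiply $Y$ by a positive constant, which tends to $\infty$ with $T$, so that
\[
Y=e^{-\kappa^-t}\varphi^-+O(\epsilon)\quad\text{in }C^2([0,3]\times\Sp).
\]

Fix smooth functions $\zeta,\xi,\beta$ of $t$ as follows. The function $\zeta$ is $0$ for $t\leq1$ and $1$ for $t\geq2$. The function $\xi$ is non-decreasing, is $0$ for $t\leq0$ and $1$ for $t\geq3$, and has $\dot\xi>0$ on $[1,2]$. The function $\beta\geq0$ is non-zero and supported in $(1,2)$.

Write $h^-=h(e^A\cdot,\cdot)$ with $A$ symmetric. Then $A$ is trace-free and $\|A\|_{C^2}\leq C\epsilon$. For $\psi\in E$ with $\|\psi\|\leq1$, change the profile on $\{t\geq0\}$ to
\begin{equation}\label{step}
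h_t=h\big(e^{(1-\zeta)A+\beta H_\psi}\cdot,\cdot\big),\qquad w=w^-+(w^+-w^-)\xi.
\end{equation}
The volume measure is still $\mu$, and $q\geq0$ for small $\epsilon$. Let $L_\psi$ be the resulting operator, and let $\bar L$ be the operator of the constant profile $(h,w^+)$. Comparing coefficients on $\{t\geq-T\}$, we have
\begin{equation}\label{expand}
L_\psi=\bar L+\beta\operatorname{div}(H_\psi\nabla\,\cdot\,)+O(\epsilon+\|\psi\|^2).
\end{equation}

Put $\tilde Y=(1-\zeta)Y+\zeta e^{-\kappa t}\varphi$. Then $L_\psi\tilde Y=LY+f_\psi$, where $f_\psi$ is supported in $[0,3]\times\Sp$ and
\begin{equation}\label{source}
f_\psi=\beta e^{-\kappa t}\operatorname{div}(H_\psi\nabla\varphi)+O(\epsilon+\|\psi\|^2).
\end{equation}
Let $Z_\psi=-L_\psi^{-1}f_\psi$ and $Y'=\tilde Y+Z_\psi$, so that $L_\psi Y'=LY$. On $\{t\geq3\}$, the function $Z_\psi$ is a sum of decaying modes of $\bar L$. Hence $Y'$ has right tail $\varphi$ provided that $\Pi Z_\psi(3)=0$.

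\textbf{Step (3)}. We solve this equation for $\psi$. Let $\bar Z=-\bar L^{-1}f_\psi$. With $\mathcal K=(-\Delta_h+\frac14(n-2)^2(w^+)^2)^{1/2}$, we have
\begin{equation}\label{green}
\bar Z(t)=-\int_0^3(2\mathcal K)^{-1}e^{-|t-t'|\mathcal K}f_\psi(t')\,dt'.
\end{equation}
So the $H^1$ norm of $\bar Z$ is at most $C\|f_\psi\|_{L^2}$ on the whole cylinder, and at most $Ce^{-cT}\|f_\psi\|_{L^2}$ on $\{t\leq-T\}$.

Test the equation $L_\psi(Z_\psi-\bar Z)=(\bar L-L_\psi)\bar Z$ against $Z_\psi-\bar Z$. Since $q\geq0$, the energy of $L_\psi$ controls the $H^1$ norm on $\{t\geq-T\}$ with a constant $C$. On $\{t\leq-T\}$ it does so with a constant that depends on the current profile but not on $T$. Using (\ref{expand}), we obtain
\[
\|Z_\psi-\bar Z\|_{H^1(\{t\geq-T\})}\leq\big[C(\epsilon+\|\psi\|)+C'e^{-cT}\big]\|f_\psi\|_{L^2},
\]
where $C'$ is independent of $T$ and $\psi$. Take $T$ so large that $C'e^{-cT}\leq\epsilon$. By (\ref{source}), (\ref{green}) and the trace theorem,
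\[
\Pi Z_\psi(3)=\mathcal D\mathcal B\psi+O(\epsilon+\|\psi\|^2),\qquad\mathcal D=\int_1^2\beta(t)e^{-\kappa t}(2\mathcal K)^{-1}e^{-(3-t)\mathcal K}\,dt.
\]
On $E$ we have $\mathcal D\geq c$. Together with (\ref{control}), this shows that the continuous map
\[
\Psi(\psi)=\psi-(\mathcal D\mathcal B)^{-1}\Pi Z_\psi(3)
\]
satisfies $\|\Psi(\psi)\|\leq C_1(\epsilon+\|\psi\|^2)$, with $C_1$ depending only on the path and on $w^0,w^1$. For small $\epsilon$, it maps the ball $\|\psi\|\leq2C_1\epsilon$ into itself. Brouwer's theorem gives $\psi=O(\epsilon)$ with $\Pi Z_\psi(3)=0$.

The norm $\|Z_\psi\|_{H^1}$ is bounded independently of $T$. After we undo the multiplication in Step (2), the change in $Y$ on the fixed region therefore tends to $0$ in $H^1$ as $T\to\infty$. We make it less than $\delta/N$.

\textbf{Step (4)}. It remains to check that (\ref{step}) has $Rc\geq0$. For $t\notin[1,2]$, we have $k=0$ and $\dot w\leq0$, so this follows from (\ref{ricci}) and the definition of a $w^0$-path. For $t\in[1,2]$, we have $-\dot w\geq c\epsilon$, while $k$, $\nabla k$ and $\dot k$ are $O(\epsilon)$. Hence
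\[
Rc(\partial_t,\partial_t)\geq c\epsilon-C\epsilon^2,\qquad \big|Rc(\partial_t,\cdot)|_{T\Sp}\big|\leq C\epsilon,\qquad Rc|_{T\Sp}\geq(c-C\epsilon)h_t.
\]
This form is positive for small $\epsilon$. All the smallness conditions on $\epsilon$ depend only on the path and on $w^0,w^1$. So we can fix $N$ first, and then perform the $N$ steps in turn.

For the left end, carry out Steps (1)--(3) in the variable $-t$. They use only that $q\geq0$ and that $q$ varies by $O(\epsilon)$ in each step. In the original variable $w$ is again decreasing, so Step (4) is unchanged.
\end{proof}

\section{A harmonic function with unbounded frequency}\label{sec freq}

In the last two sections, $v$ and $\ell$ are as in Theorem \ref{thm freq}, so that $v<\frac\ell{\ell+1}$. Fix a strictly decreasing sequence $w_i\to w_\infty=v^{\frac1{n-1}}$ with $w_1^{n-1}<\frac\ell{\ell+1}$. Let $\mathcal P_1$ be a finite profile with $h_t=h_\circ$, such that $w=1$ for $t\leq0$ and $w=w_1$ for large $t$.

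\begin{proof}[Proof of Theorem \ref{thm freq}]
\textbf{Step (1)}. Let $(h_1,\varphi_1)$ be round of degree $\ell$. By Lemma \ref{lem path}, choose $(h_{i+1},\varphi_{i+1})$ joined to it by a $w_i$-path, with eigenvalue within $1/i$ of $w_i^2\ell(\ell+n-2)$. The rate $\kappa_i$ of $\varphi_i$ on the end $(h_i,w_i)$ satisfies
\[
\kappa_i\to\kappa_\infty=w_\infty\Big(\ell+\frac{n-2}2\Big).
\]

For each $i$ we construct a finite profile $\mathcal Q_i$, with left end $(h_i,w_i)$ and right end $(h_{i+1},w_{i+1})$. Start with the constant profile $(h_{i+1},w_{i+1})$ and the solution $Y=e^{\kappa_{i+1}t}\varphi_{i+1}$. Apply Proposition \ref{prop trans} on the left, along a $w_i$-path to a round eigenpair of degree $\ell+i$, raising $w$ to a value in $(w_{i+1},w_i)$. The new left tail has rate greater than $i$. So for some $\tau$,
\begin{equation}\label{jump}
\|Y(\tau+1)\|>e^i\|Y(\tau)\|.
\end{equation}
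Apply the proposition on the left again, along a $w_i$-path to $(h_i,\varphi_i)$, raising $w$ to $w_i$. We do this with $T_0\leq\tau$ and $\delta$ so small that (\ref{jump}) persists. We obtain $\mathcal Q_i$ and a solution $Y$ of $LY=0$, which has left tail $\varphi_i$, satisfies (\ref{jump}), and has $Y-e^{\kappa_{i+1}t}\varphi_{i+1}\in H^1(\{t\geq0\})$.

\textbf{Step (2)}. We construct finite profiles $\mathcal P_i$, equal to $(h_\circ,1)$ for $t\leq0$ and with right end $(h_i,w_i)$. We also construct solutions $U_i\in H^1(\{t\leq0\})$ of $LU_i=0$ of the form
\begin{equation}\label{form}
U_i=c_ie^{\kappa_it}\varphi_i+R,\qquad c_i>0,\quad R\in H^1(\{t\geq0\}).
\end{equation}
For $i=1$, take $U_1=\alpha(t)\varphi_1$, where $\alpha$ solves the separated equation and equals $e^{(\ell+\frac{n-2}2)t}$ for $t\leq0$. Since $\alpha$ is positive, increasing and convex, (\ref{form}) holds.

Suppose that $\mathcal P_i$ and $U_i$ are given, and that $\mathcal P_i$ is constant for $t\geq T_1$. By (\ref{form}), there is $s_i\geq i$ such that
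\begin{equation}\label{calm}
\frac d{dt}\ln\|U_i(t)\|<\kappa_i+\frac1i\quad\text{on }[s_i,s_i+i].
\end{equation}
Fix a point up to which $\mathcal Q_i$ is constant, and translate $\mathcal Q_i$ so that this point is a large number $T$. Let $\mathcal P_{i+1}$ equal $\mathcal P_i$ for $t\leq T$, and the translate of $\mathcal Q_i$ for $t\geq T_1$. Translate and rescale the solution $Y$ of Step (1), so that on $\{t\leq T\}$
\[
Y=c_ie^{\kappa_it}\varphi_i+R',\qquad R'=O\big(e^{\kappa_iT+\kappa'(t-T)}\big),\quad\kappa'>\kappa_i.
\]
Let $\zeta_1$ go from $0$ to $1$ on $[T_1,T_1+1]$, and let $\zeta_2$ do so on $[T-1,T]$. Define
\[
\tilde U=U_i+\zeta_1R'\ \text{ for }t\leq T-1,\qquad\tilde U=Y+(1-\zeta_2)R\ \text{ for }t\geq T_1+1.
\]
The two formulas agree on the overlap. For the operator $L$ of $\mathcal P_{i+1}$, the function $L\tilde U$ is supported in the two unit intervals above. It tends to $0$ in $L^2$ as $T\to\infty$, because $R'$ does so on the first interval and $R$ on the second, with their derivatives. The coercivity constant of $L$ is independent of $T$. Hence
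\[
U_{i+1}=\tilde U-L^{-1}L\tilde U
\]
is a solution of the form (\ref{form}), and $\|U_{i+1}-\tilde U\|_{H^1}\to0$.

As $T\to\infty$, it follows that $U_{i+1}\to U_i$ in $H^1(\{t\leq i\})$ and smoothly on compact sets. With $\bar\kappa_i=\max\{\kappa_i,\kappa_{i+1}\}$, we also have $\|U_{i+1}(t)\|\leq Ce^{\bar\kappa_it}$ for $t\geq0$, where $C$ is independent of $T$. So we can fix $T\geq i$ so large that
\begin{equation}\label{cauchy}
\begin{aligned}
\|U_{i+1}-U_i\|_{H^1(\{t\leq i\})}&\leq2^{-i},\\
\|U_{i+1}(t)-U_i(t)\|&\leq2^{-i}e^{(\bar\kappa_i+1/i)t}\quad(t\geq0).
\end{aligned}
\end{equation}
Enlarging $T$, we arrange that $U_{i+1}$ satisfies (\ref{jump}) at the translate $\tau_i\geq i$ of $\tau$. We also arrange that it inherits from $U_i$ the finitely many strict inequalities (\ref{jump}) and (\ref{calm}) obtained so far, as well as $\|U_{i+1}(0)\|>\frac12$.

\textbf{Step (3)}. The profiles $\mathcal P_i$ stabilize on each left half-line. By Lemma \ref{lem prof}, their limit gives a complete metric with $Rc\geq0$ and $\mathrm V_M=v$. By (\ref{cauchy}), the functions $U_i$ converge to a non-zero solution $U$, which corresponds to a harmonic function $u$ with $u(p)=0$. The maximum principle and unique continuation give $\|U(t)\|>0$ for all $t$. So $U$ satisfies all the inequalities (\ref{jump}) and (\ref{calm}) in non-strict form.

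By (\ref{jump}), we have $\frac d{dt}\ln\|U\|\geq i$ at some point of $[\tau_i,\tau_i+1]$. Thus (\ref{freq}) gives (ii). By (\ref{calm}) and (\ref{freq}), we have $\F_u\leq\ell+o(1)$ on $[b(s_i),b(s_i+i)]$. The ratio of these endpoints tends to $\infty$, which gives (iii).

Finally, write $U=U_{i_0}+\sum_{i\geq i_0}(U_{i+1}-U_i)$ with $i_0$ large. Then (\ref{form}) and (\ref{cauchy}) show that $\|U(t)\|\leq C_\epsilon e^{(\kappa_\infty+\epsilon)t}$ for $t\geq0$ and every $\epsilon>0$. Both $\ln F$ and $\ln\rho$ equal $(w_\infty+o(1))t$. Hence $\|u(t)\|\leq C_\epsilon\rho^{\ell+\epsilon}$ for $t\geq0$ and every $\epsilon>0$. Now (i) follows from the mean value inequality $\sup_{B_r}u^2\leq C(n)\mathrm{Vol}(B_{2r})^{-1}\int_{B_{2r}}u^2$ of Li and Schoen \cite{LS}.
\end{proof}

\section{Manifolds with few polynomial growth harmonic functions}\label{sec dim}

\begin{proof}[Proof of Theorem \ref{thm dim}]
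Let $D=\dim\mathscr H_{\ell-1}(\R^n)-1$. This is the dimension of the span of the spherical harmonics of degrees $1,\dots,\ell-1$. Put $\Omega=(-1,0)\times\Sp$. Among the functions with mean zero on each slice, choose a countable subset of $C_c^\infty(\Omega)$ which is dense in $L^2(\Omega)$. List its $(D+1)$-tuples in a sequence $\Sigma_1,\Sigma_2,\dots$, in which each tuple occurs infinitely often.

\textbf{Step (1)}. Starting from $\mathcal P_1$, we construct finite profiles $\mathcal P_i$ with right end $(h_\circ,w_i)$. Suppose that $\mathcal P_i$ is given, with operator $L$. Imposing $D$ linear conditions, we find a linear combination $\sigma_i$ of the entries of $\Sigma_i$, with coefficient vector of length $1$, such that $Y=L^{-1}\sigma_i$ contains no spherical harmonic of degree less than $\ell$ for large $t$.

If $Y=0$ for large $t$, lower $w$ slowly to $w_{i+1}$ beyond the support of $Y$. Otherwise the right tail of $Y$ is round of degree at least $\ell$. In that case, use Lemma \ref{lem path} and Proposition \ref{prop trans} to carry it to degree $\ell+i$, while lowering $w$ to $w_{i+1}$. In both cases we obtain $\mathcal P_{i+1}$, a function $Y_i\in H^1$ with $LY_i=\sigma_i$ for this profile, and a number $t_i\geq i$ such that
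\begin{equation}\label{fast}
|Y_i|+|\dot Y_i|\leq e^{-it_i}\quad\text{on }[t_i,t_i+1]\times\Sp.
\end{equation}
We make all later changes in $\{t>t_i+1\}$. By Lemma \ref{lem prof}, the limit profile gives a complete metric with $Rc\geq0$ and $\mathrm V_M=v$. Its operator satisfies $LY_i=\sigma_i$ on $\{t\leq t_i+1\}$ for every $i$.

\textbf{Step (2)}. Let $u$ be a harmonic function of polynomial growth with $u(p)=0$. Since $F,\rho\leq e^t$, we have $|U|\leq Ce^{At}$ for $t\geq0$ and some $A$. Let $\chi_i(t)$ be translates of a fixed cut-off function, equal to $1$ for $t\leq t_i$ and to $0$ for $t\geq t_i+1$. Both $U$ and $Y_i$ lie in $H^1(\{t\leq t_i+1\})$, so Green's identity gives $\int U\,L(\chi_iY_i)=0$. By (\ref{fast}),
\begin{equation}\label{pair}
\Big|\int\sigma_iU\Big|=\Big|\int(\ddot\chi_iY_i+2\dot\chi_i\dot Y_i)U\Big|\leq Ce^{(A-i)t_i}\to0.
\end{equation}

Suppose that there are $D+1$ linearly independent such functions. By unique continuation, the corresponding $U^0,\dots,U^D$ are independent on $\Omega$. So some tuple $\Sigma=(\sigma^0,\dots,\sigma^D)$ in our list makes the matrix $\big(\int\sigma^\alpha U^\beta\big)$ invertible. For the infinitely many $i$ with $\Sigma_i=\Sigma$, the vector $\big(\int\sigma_iU^\beta\big)_\beta$ is then bounded away from $0$. This contradicts (\ref{pair}). Adding the constants, we get $\dim\bigcup_d\mathscr H_d(M)\leq D+1$.
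\end{proof}

Some restriction on $v$ is necessary for non-existence. If $\mathrm V_M$ is close enough to $1$, then by the volume rigidity and spectral convergence theorems of \cite{CC}, the cross sections of all tangent cones at infinity have a common spectral gap above their first non-zero eigenvalues. In that situation \cite[Theorem 4.3]{X1} provides a non-constant harmonic function of polynomial growth.

\begin{question}\label{q2}
If $Rc\geq0$ and $\mathrm V_M>\frac12$, does $M^n$ always admit a non-constant polynomial growth harmonic function?
\end{question}

\end{document}
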